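\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\wC}{\widetilde C}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lem}{Lemma}

\begin{document}

\title[Schauder's conjecture]{A short proof of Cauty's generalisation of the Schauder fixed point conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Cauty's Lefschetz theorem for compact self-maps of a finite union of relatively closed convex sets in a Hausdorff topological vector space. The main point is that averaging $p$ nearby points kills homology modulo $p$ in all large degrees. Neither algebraic absolute neighbourhood retracts nor a reduction to the metrisable case are needed.
\end{abstract}

\maketitle

\section{Introduction}

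By a compact map we mean a continuous map whose values all lie in one compact subset of its target. The Lefschetz number $\La(f)$ of a self-map is understood in Leray's sense and is taken in rational Alexander--Spanier cohomology.

The purpose of this note is to give a new proof of the following result of Cauty \cite{C5}.

\medskip\noindent
{\bf Theorem.} {\it Let $E$ be a Hausdorff topological vector space, and let $C\subset E$ be the union of convex sets $C_1,\dots,C_n$, each closed in $C$. Then $\La(f)$ is defined for every compact map $f:C\to C$, and $f$ has a fixed point whenever $\La(f)\ne0$.}

\medskip
The case $n=1$ contains Schauder's conjecture. Cauty's first argument for that case \cite{C2}, expanded by Dobrowolski \cite{Do}, has an error, as he reports in \cite{C4}. He replaced it by the theory of algebraic absolute neighbourhood retracts \cite{C3}. The only earlier proof of the full theorem that we know, that of \cite{C5}, has three stages. It starts from Theorem~8 of \cite{C3}, by which metrisable convex sets are such retracts; this is the long part, and \cite{C4} gives an outline of it. It then patches algebraic realisations over the intersections of the $C_i$. Finally it removes metrisability by means of free convex sets and a spectral theorem for inverse systems of compacta. We use none of these results.

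Without local convexity, a convex combination of nearby points is known to stay nearby only when the number of points is bounded in advance. This controls homology in any bounded range of degrees, and the difficulty lies in the remaining degrees. Our observation is that, modulo a prime $p$, all large degrees are controlled by a single convex combination, the average of $p$ points (Lemma~4). It follows that, near a compact set, the homology of $C$ modulo $p$ has finite total rank (Lemma~5). A trace computation then shows that $p$ divides $\La(f)$ if $f$ has no fixed point. As $p$ is arbitrary, $\La(f)=0$.

Two features of \cite{C5} are kept: $\La(f)$ is computed on a finite polyhedron, and the proof ends with a chain map of finite rank whose diagonal vanishes. Other borrowed ideas are credited where they occur. Apart from textbook algebraic topology, we quote only McCord's criterion for weak equivalences. The use of finite coefficients is essential to our method, which does not reprove Theorem~8 of \cite{C3}.

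\section{Preliminaries}

The letters $E$, $C$, $C_i$ and $f$ keep the meaning they have in the theorem, $X$ is a compact subset of $C$ containing $f(C)$, and $p$ is a prime. Unless otherwise stated, $S(Y)$, $H(Y)=\bigoplus_q H_q(Y)$ and $H^*(Y)$ denote singular chains, homology and cohomology with coefficients in $\Fp$. Neighbourhoods of $0$ in $E$ are taken open and balanced. Given a finite family of sets $A_i$, the letter $s$ denotes a nonempty set of indices, $|s|$ is its cardinality, and $A_s=\bigcap_{i\in s}A_i$.

A linear map of graded vector spaces has \emph{finite rank} if its image, all degrees taken together, is finite-dimensional. An endomorphism $u$ of degree $0$ and finite rank has a Lefschetz number $\La(u)=\sum_q(-1)^q\tr u_q$, which agrees with Leray's. We have $\La(uv)=\La(vu)$ if one of $u,v$ has finite rank. For a chain endomorphism $u$ of finite rank, Hopf's formula $\La(u)=\La(u_*)$ holds. See \cite{GD} for these facts.

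\begin{lem}
The number $\La(f)$ is defined and is an integer. The endomorphism $f_*$ of $H(C)$ has finite rank, and $\La(f_*)\in\Fp$ is the residue of $\La(f)$ modulo $p$.
\end{lem}

\begin{proof}
For each $s$ with $C_s\ne\emptyset$, choose $c_s\in C_s$. The corresponding open sets $C\setminus\bigcup_{i\notin s}C_i$ cover $C$. Let $(\phi_s)$ be a partition of unity on $X$ subordinate to them, and put $\rho(x)=\sum_s\phi_s(x)c_s$. Let $P_i\subset C_i$ be the convex hull of the $c_s$ with $i\in s$. Since $E$ is Hausdorff, $P=\bigcup_iP_i$ is a compact polyhedron.

If $x\in X\cap C_i$ and $\phi_s(x)>0$, then $i\in s$. Hence $\rho(x)\in P_i$, and the segment from $x$ to $\rho(x)$ lies in $C_i$. So $f$ is homotopic to $\rho f:C\to P$ followed by the inclusion of $P$ in $C$. Alexander--Spanier cohomology is homotopy invariant on all spaces \cite[\S6.5]{Sp}, as is singular homology. In both theories $f$ therefore induces a map of finite rank, with the same Lefschetz number as $\rho f|P:P\to P$. By Hopf's formula for an integral cellular chain map, the rational Lefschetz number of a self-map of $P$ is an integer, whose residue is the Lefschetz number over $\Fp$.
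\end{proof}

Two nearby points of $C$ need not lie in a common $C_i$. To deal with this we use the usual thickening of a cover (compare \cite{Se}). Let $\Sigma$ be the standard simplex of $\RR^n$, put
$$
\wC=\{(x,t)\in C\times\Sigma\ :\ x\in C_i\text{ whenever }t_i>0\},
$$
and let $\pi:\wC\to C$ be the projection.

\begin{lem}
For every open subset $O$ of $C$, the map $\pi_*:H(\pi^{-1}(O))\to H(O)$ is an isomorphism.
\end{lem}

\begin{proof}
By McCord's criterion \cite[Theorem~6]{Mc}, a continuous map $g:Y\to Z$ is a weak homotopy equivalence, and so induces an isomorphism in singular homology, provided that $g^{-1}(B)\to B$ is a weak homotopy equivalence for every $B$ in some base of open sets of $Z$.

As the $C_i$ are closed in $C$, the space $O$ has a base of sets $B=(x+V)\cap C$, where $x\in O$ and $V$ is a neighbourhood of $0$ such that $B$ meets only those $C_i$ which contain $x$. The homotopy $(1-\lambda)y+\lambda x$ contracts $B$ to $x$. With $t$ kept fixed, it also deforms $\pi^{-1}(B)$ onto the simplex $\pi^{-1}(x)$. Thus $B$ and $\pi^{-1}(B)$ are both contractible.
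\end{proof}

Let $(U_i)_{i\in I}$ be a finite family of open subsets of a space, with union $U$. Regard each $s\subset I$ as an oriented face of the simplex with vertex set $I$. The \emph{Mayer--Vietoris complex} of the family is
$$
M=\bigoplus_sM_s,\qquad M_s=S(U_s)\otimes s,
$$
a subcomplex of the tensor product of $S(U)$ with the simplicial chain complex of that simplex. Thus $\sigma\otimes s$ has degree $\dim\sigma+|s|-1$, and the differential is $d=d'+d''$, where
$$
d'(\sigma\otimes s)=\partial\sigma\otimes s,\qquad
d''(\sigma\otimes s)=(-1)^{\dim\sigma}\sigma\otimes\partial s.
$$
The chain map $\ep:M\to S(U)$ sends $\sigma\otimes s$ to $\sigma$ if $|s|=1$, and to $0$ otherwise. For $A\subset U$, we write $M(A)$ for the subcomplex $\bigoplus_sS(A\cap U_s)\otimes s$.

The next lemma is a chain-level form of a finiteness argument that goes back to Wilder (see \cite[\S II.17]{Br}).

\begin{lem}
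Let $U_i^0\subset U_i^1\subset\dots\subset U_i^r$, for $i$ in a finite set $I$, be open subsets of a space, and put $U^j=\bigcup_iU_i^j$. Suppose that $H(U_s^j)\to H(U_s^{j+1})$ has finite rank for all $s$ and all $j<r$. Let $M$ be the Mayer--Vietoris complex of $(U_i^0)$. Then there are chain maps
$$
S(U^0)\xrightarrow{\ \kappa\ }M\xrightarrow{\ \theta\ }S(U^r)
$$
such that

$(i)$ $\theta_*\kappa_*$ is the map induced by the inclusion of $U^0$ in $U^r$;

$(ii)$ $\kappa(S(A))\subset M(A)$ for all $A\subset U^0$, and $\theta(M_s)\subset\sum_{i\in s}S(U_i^r)$ for all $s$;

$(iii)$ $\theta(M_s)$ is finite-dimensional if $|s|\le r$.

\noindent In particular, $H_q(U^0)\to H_q(U^r)$ has finite rank for $q<r$.
\end{lem}

\begin{proof}
Put $S'(A)=\sum_iS(A\cap U_i^0)$. For a fixed singular simplex $\sigma$ of $S'(A)$, the generators $\sigma\otimes s$ of $M$ form, under $d''$, the chain complex of a simplex. Hence $\ep:M(A)\to S'(A)$ is onto, and filtering by $\dim\sigma$ shows that its kernel has zero homology.

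We construct a chain section $\kappa'$ of $\ep:M\to S'(U^0)$ by induction on dimension, so that $\kappa'\sigma\in M(A)$, where $A$ is the image of $\sigma$. Choose $b\in M(A)$ of degree $\dim\sigma$ with $\ep b=\sigma$. Then $db-\kappa'\partial\sigma$ is a cycle of $M(A)\cap\ker\ep$, so it equals $dc$ for some $c$ in that complex. Put $\kappa'\sigma=b-c$. Subdivision gives a chain map $S(U^0)\to S'(U^0)$ which is a homotopy inverse of the inclusion and does not enlarge supports \cite[\S4.4]{Sp}. Let $\kappa$ be this map followed by $\kappa'$. Then $\ep_*\kappa_*$ is the identity, and the first half of (ii) holds.

Now let $M^j$ be the Mayer--Vietoris complex of $(U_i^j)$, and $\iota_j:M^j\to M^{j+1}$ the inclusion. Over a field, every complex is homotopy equivalent to its homology. So each inclusion $S(U_s^j)\to S(U_s^{j+1})$ is homotopic to a chain map of finite rank. The direct sum of these homotopies is a map $h_j$, sending each $M_s^j$ into $M_s^{j+1}$, for which $\varphi_j=\iota_j-d'h_j-h_jd'$ has finite rank. Put
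$$
\theta_j=\iota_j-dh_j-h_jd=\varphi_j-\nu_j,\qquad\text{where }\nu_j=d''h_j+h_jd'',
$$
and let $\theta=\ep\,\theta_{r-1}\cdots\theta_0$.

Each $\theta_j$ is a chain map homotopic to $\iota_j$, which gives (i). It sends $M_s^j$ into $\bigoplus_{s'\subset s}M_{s'}^{j+1}$, which gives the second half of (ii). When the product defining $\theta$ is expanded, every term has finite rank except possibly $\pm\ep\,\nu_{r-1}\cdots\nu_0$. Each $\nu_j$ lowers $|s|$ by one and vanishes when $|s|=1$, so this term vanishes on $M_s$ if $|s|\le r$. This proves (iii). Finally, only summands with $|s|\le q+1$ contribute to the degree $q$ part of $M$, so the last assertion follows from (i) and (iii).
\end{proof}

\section{A finiteness property of finite unions of convex sets}

We show in this section that a compact subset of $C$ has neighbourhoods whose homology has finite-dimensional image in any prescribed larger neighbourhood. The essential step is a statement about locally defined means.

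Let $G=\mathbb Z/p$. For a $G$-space $T$, let $H_G^*(T)=H^*(EG\times_GT)$ be its Borel cohomology, an algebra over $H^*(BG)$. Restriction to a fibre $T$ assigns to each class its \emph{underlying class} in $H^*(T)$. We recall two standard facts (see \cite[Chapter~III]{tD} and \cite[\S\S9--10]{MS}).

\smallskip
(a) If $(T,D)$ is a finite $G$-CW pair and $G$ acts freely outside $D$, then the natural map $H^*(T/G,D/G)\to H_G^*(T,D)$ is an isomorphism.

\smallskip
(b) Let $R$ be a real representation of $G$ of dimension $k$, with one-point compactification $R^+$. The associated bundle over $BG$ is orientable over $\Fp$. So there are a Thom class in $H_G^k(R^+,\infty)$, whose underlying class generates $H^k(R^+,\infty)$, and an Euler class $e(R)\in H^k(BG)$. The Euler class is multiplicative in direct sums, and it vanishes in $H_G^*(T)$ if there is an equivariant map $T\to R\setminus\{0\}$. The Thom class of $R\oplus R'$ restricts on $(R')^+$ to $e(R)$ times the Thom class of $R'$.

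\smallskip
That a globally defined mean restricts the homology of a space is classical; see Eckmann \cite{Ec} and Sigmon \cite{Si}. The class $\xi$ below is Steenrod's external power \cite{SE}, and comparing it with the free action off the diagonal is the method of Smith theory, used for embedding problems by Wu \cite{Wu}.

\begin{lem}
Let the space $Y$ be covered by open sets $Y_1,\dots,Y_m$, and put $W=\bigcup_i(Y_i)^p\subset Y^p$. Let $\mu:W\to Z$ be a continuous map invariant under cyclic permutation of the coordinates, and put $u(y)=\mu(y,\dots,y)$. Then $u_*:H_q(Y)\to H_q(Z)$ is zero for all $q>m$.
\end{lem}

\begin{proof}
Every class in $H_q(Y)$ comes from a finite simplicial complex of dimension $q$ mapping to $Y$. Pulling back the cover and $\mu$, we may assume that $Y$ is such a complex. Let $z\in H_q(Y)$, $\beta\in H^q(Z)$ and $\alpha=u^*\beta$. We must show that $\langle\alpha,z\rangle=0$.

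Let $G$ permute the coordinates of $Y^p$ cyclically. As $p$ is prime, the action is free outside the diagonal $D$, which we identify with $Y$. We also view $\alpha$ as a class in $H^*_G(D)=H^*(BG\times Y)$. Let $R$ be the representation $\{t\in\RR^p:\sum_k t_k=0\}$, and put $e=e(R)\in H^{p-1}(BG)$. We shall extend $e^q\alpha$ from $D$ to $Y^p$ in two ways.

First, $\alpha$ is the pull-back of the generator of $H^q((\RR^q)^+)$ by some map $v:Y\to(\RR^q)^+$. To obtain $v$, lift a simplicial cocycle representing $\alpha$ to an integral cochain, send the $(q-1)$-skeleton to $\infty$, and map each $q$-simplex with the degree which that cochain prescribes. The $p$-fold smash power of $v$ gives an equivariant map
$$
Y^p\longrightarrow\big((\RR^q)^p\big)^+=(R^q\oplus\RR^q)^+,
$$
where the summand $\RR^q$ is the diagonal. On $D$ this map is $v$. By (b), the Thom class pulls back to a class $\xi\in H_G^{pq}(Y^p)$ with $\xi|D=e^q\alpha$ and with underlying class $\pm\alpha\times\dots\times\alpha$.

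Next, let $\phi:Y\to\RR^m$ be a partition of unity subordinate to $(Y_i)$. Let $W'$ be the open set of points $(y_1,\dots,y_p)$ for which the vectors $\phi(y_k)$ are not all equal. Then $Y^p=W\cup W'$. The equivariant map
$$
(y_k)_{k\in G}\longmapsto\big(\phi(y_k)-\phi(y_{k+1})\big)_{k\in G}\in R^m
$$
has no zero on $W'$, so $e^m=0$ in $H_G^*(W')$. Being invariant, $\mu$ induces a map $EG\times_GW\to Z$; let $\bar\beta\in H_G^q(W)$ be the pull-back of $\beta$. The class $e^m\bar\beta$ vanishes on $W\cap W'$. By the Mayer--Vietoris sequence it extends to a class $\eta$ on $Y^p$, and $\eta|D=e^m\alpha$.

The difference $\xi-e^{q-m}\eta$ vanishes on $D$, so by (a) it is pulled back from $Y^p/G$. Since $q>m$ and the underlying class of $e$ is zero, the underlying class of this difference is $\pm\alpha\times\dots\times\alpha$. Hence $\alpha\times\dots\times\alpha$ is pulled back from $Y^p/G$.

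On the other hand, $z\times\dots\times z$ maps to zero in $H_{pq}(Y^p/G)$. Indeed, triangulate $Y^p$ by the barycentric subdivision of its product cell structure. A simplex preserved by $G$ is fixed pointwise and so lies in $D$; thus $G$ permutes the $pq$-simplices freely. The class $z\times\dots\times z$ is invariant, because the sign $(-1)^{q^2(p-1)}$ equals $1$ in $\Fp$. As its degree is the top one, it is represented by a unique simplicial cycle. This cycle is invariant, hence of the form $\sum_{g\in G}gc$, and its image in $Y^p/G$ is $p$ times that of $c$, which is zero. We conclude that
$$
\langle\alpha,z\rangle^p=\pm\langle\alpha\times\dots\times\alpha,\ z\times\dots\times z\rangle=0,
$$
as required.
\end{proof}

\begin{lem}
Let $U$ be open in $C$ and let $K\subset U$ be compact. There is an open subset $O$ of $C$ such that $K\subset O\subset U$ and $H(O)\to H(U)$ has finite rank.
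\end{lem}

\begin{proof}
For each integer $r\ge p$ we shall find an open set $O_r$, with $K\subset O_r\subset U$, and an integer $m_r$ such that
\begin{equation}
H_q(O_r)\to H_q(U)\ \text{ has finite rank for $q<r$ and is zero for $q>m_r$.}
\end{equation}
Then $O=O_p\cap O_r$ has the required property as soon as $r>\max(p,m_p)$.

Choose neighbourhoods $V_0,\dots,V_r$ of $0$ with $(K+V_r)\cap C\subset U$ and $V_j+V_j\subset V_{j+1}$. Choose a finite set $F\subset K$ with $K\subset F+V_0$, and put $O_r=(F+V_0)\cap C$ and $m_r=n|F|$. For $(a,i)\in F\times\{1,\dots,n\}$ and $0\le j\le r$, consider the open subset
$$
Y_{a,i}^j=\{(x,t)\in\wC\ :\ x\in a+V_j,\ t_i>0\}
$$
of $\wC$. Let $Y^j$ be the union of these $m_r$ sets. Then $Y^0=\pi^{-1}(O_r)$ and $\pi(Y^r)\subset U$. By Lemma~2, it suffices to prove the two assertions of (1) for $\pi_*:H_q(Y^0)\to H_q(U)$.

If $p$ points lie in the same $Y_{a,i}^0$, the average of their projections lies in $C_i$. It also lies in $a+V_r$, since $p\le2^r$, and hence in $U$. Apply Lemma~4 with this average as $\mu$ and with $Z=U$. Then $u=\pi$, so $\pi_*$ is zero for $q>m_r$.

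Now let $j<r$, and let $s$ be a set of pairs $(a,i)$ such that $Y_s^j$ contains a point $(x',t')$. Let $J$ be the set of indices $i$ occurring in $s$, and $b$ the barycentre of the corresponding face of $\Sigma$. Every $(x,t)\in Y_s^j$ has $t_i>0$ for $i\in J$, and thus $x\in C_J$. Move $(x,t)$ linearly to $(x,b)$, and then linearly to $(x',b)$. The first motion stays in $Y_s^j$. The second stays in $Y_s^{j+1}$, because $C_J$ is convex and $V_j+V_j\subset V_{j+1}$. So the inclusion $Y_s^j\to Y_s^{j+1}$ is null-homotopic, and has finite rank in homology. By Lemma~3, $H_q(Y^0)\to H_q(Y^r)$ has finite rank for $q<r$, and therefore so has $\pi_*$.
\end{proof}

\section{Proof of the theorem}

By Lemma~1, $\La(f)$ is defined and is an integer. Suppose that $f$ has no fixed point, and let $p$ be any prime.

Since $C$ is Hausdorff and $X$ is compact, we can cover $X$ by open subsets $U_1,\dots,U_m$ of $C$ such that
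\begin{equation}
f(U_i)\cap U_i=\emptyset\qquad(1\le i\le m).
\end{equation}
Choose compact sets $K_i\subset U_i$ whose union is $X$. Starting from $U_i^m=U_i$, we construct by descending induction open neighbourhoods $U_i^j$ of $K_i$ in $C$ which satisfy the hypothesis of Lemma~3 with $r=m$.

Given the $U_i^{j+1}$, Lemma~5 provides for each $s$ an open set $O(s)$ such that $K_s\subset O(s)\subset U_s^{j+1}$ and $H(O(s))\to H(U_s^{j+1})$ has finite rank. Put $U_i^j=(K_i+V)\cap C$, where the neighbourhood $V$ of $0$ is so small that $U_s^j\subset O(s)$ for every $s$. Such a $V$ exists. Otherwise there would be, for some $s$, a net of points $y_V\in C\setminus O(s)$ with $y_V\in K_i+V$ for all $i\in s$. By compactness a subnet would converge to a point of $K_s$, which is impossible as $O(s)$ is open.

Let $M$, $\kappa$ and $\theta$ be given by Lemma~3, and regard $\theta$ as a map into $S(C)$. By (iii), $\theta$ has finite rank, since every $s$ has at most $m$ elements. As $f(C)\subset X\subset U^0$, the map $f$ induces a chain map $f_\#:S(C)\to S(U^0)$. Consider the chain map of finite rank
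$$
\psi=\kappa\, f_\#\,\theta:M\longrightarrow M.
$$
Commutativity of the trace, Hopf's formula and (i) give
$$
\La(\psi)=\La(\theta\,\kappa\, f_\#)=\La(f_*).
$$

By (ii), we have
$$
\psi(M_s)\subset\sum_{i\in s}M\big(f(U_i)\big).
$$
For $i\in s$, the component of $M(f(U_i))$ in $M_s$ is $S(f(U_i)\cap U_s^0)\otimes s$. This is zero by (2), because $U_s^0\subset U_i$. So all the diagonal blocks of $\psi$ in the decomposition $M=\bigoplus_sM_s$ vanish, and $\psi$ has trace zero in every degree.

Thus $\La(f_*)=0$ in $\Fp$, and by Lemma~1 the prime $p$ divides $\La(f)$. This holds for every prime, so $\La(f)=0$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Br} G. E. Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem{C2} R. Cauty, \emph{Solution du probl\`eme de point fixe de Schauder}, Fund. Math. 170 (2001), 231--246.

\bibitem{C3} R. Cauty, \emph{R\'etractes absolus de voisinage alg\'ebriques}, Serdica Math. J. 31 (2005), 309--354.

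\bibitem{C4} R. Cauty, \emph{Points fixes des applications compactes dans les espaces ULC}, arXiv:1010.2401.

\bibitem{C5} R. Cauty, \emph{Une g\'en\'eralisation de la conjecture de point fixe de Schauder}, arXiv:1201.2586.

\bibitem{tD} T. tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.

\bibitem{Do} T. Dobrowolski, \emph{Revisiting Cauty's proof of the Schauder conjecture}, Abstr. Appl. Anal. 2003, no.~7, 407--433.

\bibitem{Ec} B. Eckmann, \emph{R\"aume mit Mittelbildungen}, Comment. Math. Helv. 28 (1954), 329--340.

\bibitem{GD} A. Granas and J. Dugundji, \emph{Fixed point theory}, Springer, 2003.

\bibitem{Mc} M. C. McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. 33 (1966), 465--474.

\bibitem{MS} J. W. Milnor and J. D. Stasheff, \emph{Characteristic classes}, Princeton University Press, 1974.

\bibitem{Se} G. Segal, \emph{Classifying spaces and spectral sequences}, Publ. Math. IH\'ES 34 (1968), 105--112.

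\bibitem{Si} K. Sigmon, \emph{Acyclicity of compact means}, Michigan Math. J. 16 (1969), 111--115.

\bibitem{Sp} E. H. Spanier, \emph{Algebraic topology}, McGraw-Hill, 1966.

\bibitem{SE} N. E. Steenrod and D. B. A. Epstein, \emph{Cohomology operations}, Princeton University Press, 1962.

\bibitem{Wu} W.-T. Wu, \emph{A theory of imbedding, immersion, and isotopy of polytopes in a Euclidean space}, Science Press, Peking, 1965.

\end{thebibliography}

\end{document}
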